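\documentclass[12pt,paper=a4,headings=small,parskip=half]{scrartcl}
\setkomafont{sectioning}{\rmfamily\bfseries}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\IQ}{\mathbb{Q}}\newcommand{\IZ}{\mathbb{Z}}\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}\newcommand{\IA}{\mathbb{A}}\newcommand{\IP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\St}{St}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\BC}{BC}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
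\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Not}[Theorem]{Notation}

\begin{document}
\title{\large A Gross-Zagier Formula for Saito-Kurokawa Lifts to U(n+1,1)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be an imaginary quadratic field of odd discriminant. From the toroidal boundary of the Shimura varieties for $U(n+1,1)$, $4\mid n$, we construct homologically trivial cycles with Hecke eigenvalues of Saito-Kurokawa type. We prove that their height is given by the central derivative of an $L$-function of degree $n$ over $F$. It follows that a simple central zero produces a cycle of infinite order, as predicted by Beilinson and Bloch. This holds for conjugate self-dual representations of $GL(2r)$ over $F$, for every $r$ and every regular infinity type avoiding a fixed bounded interval, under local conditions of Heegner type. It applies to twisted spinor $L$-functions of Siegel cuspforms of genus two.
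\end{abstract}

\section*{Introduction}
Let $\sigma$ be a cuspidal automorphic representation of $PGL(2)$ over $\IQ$. Its Saito-Kurokawa lifts to $GSp(4)$ have the parameter
\begin{align}\label{eq:SK}
\sigma\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}\text{,}
\end{align}
and the sign $\epsilon(\sigma,1/2)$ decides which of them are automorphic. R\"osner \cite{Roesner} has used this to compute the Saito-Kurokawa part of the inner cohomology of Siegel threefolds. The same Hecke eigenvalues occur at the boundary, so the argument of Manin and Drinfeld cannot split the boundary from the inner cohomology. Harder \cite{Harder} proposed that for $L(\sigma,1/2)=0$ this yields the mixed motive predicted by Beilinson and Bloch, compare \cite[Rem.~2.3]{Petersen}. Its height should be the derivative $L'(\sigma,1/2)$ in the constant term of an Eisenstein series. Parameters of the shape \eqref{eq:SK} exist in every rank, and we address the question: \emph{Does the boundary of a Shimura variety satisfy a Gross-Zagier formula?}

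We prove that it does for ball quotients of arbitrarily large dimension. Let $\sigma$ be an automorphic representation of a definite unitary group in $n$ variables over $F$, and let $L(s)$ be a suitable twist of its standard $L$-function. Let $X$ be a compactified Shimura variety for $U(n+1,1)$ with boundary $D$. Then $\sigma$ cuts out a subspace $A\subseteq H^n(D)$, and each Galois equivariant endomorphism $T$ of $A$ defines a cycle $Z_T$ on $X\times D$. Under the conditions of Notation~\ref{not:hyp}, which include $L(1/2)=0$, Theorem~\ref{thm:main} states
\begin{align*}
\langle Z_T,Z_{T'}\rangle=c\cdot\frac{L'(1/2)}{L(3/2)}\cdot\tr(T'^*\cM T)\text{.}
\end{align*}
Here $c\neq0$ is explicit and $\cM$ is a product of local intertwining operators. Theorem~\ref{thm:BB} deduces the existence of cycles of infinite order for representations of $GL(2r)$.

For $GL(2)$, height formulas are due to Gross and Zagier \cite{GZ}, S.~Zhang \cite{Zhang} and Yuan, Zhang and Zhang \cite{YZZ}. In higher rank Li and Liu \cite{LL1,LL2} have obtained cycles of infinite order from special cycles. They assume the minimal infinity type and a totally real base field different from $\IQ$, and their height formula assumes the modularity of Kudla's series. Liu \cite{Liu1,Liu2} has recently extended that framework to general weights; the formula announced in \cite{Liu1} is for rank two. Our cycles, base field and infinity types all differ from those of \cite{LL1,LL2}, and no generating series is involved. The closest work in method is by Bajpai and Cavicchi \cite{BC}. They construct Harder's extensions for Picard surfaces and outline a program for computing their heights. Parameters like \eqref{eq:SK} have also been used to construct Selmer classes by $p$-adic deformation \cite{SU,BeCh}.

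In Section~\ref{sec:cycles} we define the cycles. In Section~\ref{sec:arch} we show that an Eisenstein series is a Green current for them, following Harder's idea. In Section~\ref{sec:fin} we show that the non-archimedean places contribute nothing. The main point there is that the cycles stay homologically trivial on every single component of a bad fibre. Section~\ref{sec:formula} contains the height formula and Section~\ref{sec:appl} the applications.

Ramification is only allowed at primes that split in $F$. We prove non-vanishing in the Chow group and make no claim about Abel-Jacobi images. The Siegel threefold itself is not treated.

\section{Preliminaries}
Fix $F=\IQ(\delta)\subseteq\IC$ with $\delta=i\sqrt\Delta$, where the discriminant $-\Delta$ is odd. Let $\mathfrak o$ be its ring of integers and $|\cdot|_F$ its idele norm. The adeles of $\IQ$ are $\IA=\IR\times\IA_f$.

Fix $n>0$ with $4\mid n$. The standard hermitian space $V_0=F^n$ is split at all primes, so it contains a lattice $\Lambda_0$ with dual $\delta^{-1}\Lambda_0$. Extend its form $h$ to $V=Fe_+\oplus V_0\oplus Fe_-$, where $e_\pm$ are isotropic, orthogonal to $V_0$, and $h(e_+,e_-)=\delta$. Let $G=U(V)$. The stabilizer of $Fe_+$ is $P=MN$ with $M(\IQ)=F^\times\times U(V_0)$. It acts on $e_+$ by a character $t$ and has modulus $|t|_F^{n+1}$. Let $K(1)\subseteq G(\IA_f)$ be the stabilizer of $\mathfrak oe_+\oplus\Lambda_0\oplus\mathfrak oe_-$. It is a product of special maximal compact subgroups. Its principal congruence subgroup of level $m$ is $K(m)$.

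Choose coordinates $w$ on $V_0\otimes\IR$ with $h(w,w)=2\sqrt\Delta\,|w|^2$. The negative lines $\IC(\tau e_++w+e_-)$ form the domain
\begin{align*}
\mathbb B=\{(\tau,w)\in\IC\times\IC^n\,|\,y:=\operatorname{Im}\tau-|w|^2>0\}\text{.}
\end{align*}
The Weyl element $\iota:e_+\mapsto e_-\mapsto-e_+$, trivial on $V_0$, acts by $(\tau,w)\mapsto(-1/\tau,w/\tau)$. Extend $|t|_F$ to $G(\IA_f)=P(\IA_f)K(1)$ by right invariance. Then $\by=|t|_F\,y$ is a $P(\IQ)$-invariant function on $\mathbb B\times G(\IA_f)$.

For neat $K$ the Shimura variety $Y_K=G(\IQ)\backslash\mathbb B\times G(\IA_f)/K$ has a canonical smooth projective toroidal compactification $X_K$ over $F$ \cite{Pink}. The components of its boundary $D_K$ are indexed by the cusps $P(\IQ)\backslash G(\IA_f)/K$. They are abelian varieties with coordinate $w$, isogenous to $(\IC/\mathfrak o)^n$. A neighbourhood of such a component is a disc bundle in its normal bundle, whose dual is ample. For a cusp of width $\kappa$ the fibre coordinate is $q=\exp(2\pi i\tau/\kappa)$, and the metric is given by $u_K:=-\log\|q\|^2=4\pi y/\kappa$. Especially,
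\begin{align}\label{eq:u}
u_{K(m)}=\tfrac{4\pi}{m}\,\by\text{.}
\end{align}
The action of $G(\IA_f)$ gives finite flat maps $f:X_{K'}\to X_K$. They satisfy $f^*D_K=e_fD_{K'}$ and $f^*u_K=e_fu_{K'}$, where the ramification index $e_f$ depends on the cusp.

We recall Beilinson's height pairing \cite{Beilinson} in the form of \cite[\S6, App.~B]{LL1}. Let $W$ be smooth projective of dimension $2k-1$ over a number field, with good reduction above a prime $\ell$. We call a cycle of codimension $k$ with complex coefficients \emph{admissible} if it is homologically trivial and its class in the absolute cohomology $H^{2k}(W_v,\IQ_\ell(k))\otimes_\IQ\IC$ vanishes at every finite place $v\nmid\ell$. On admissible cycles there is a hermitian pairing $\langle Z,Z'\rangle$ with values in $\IQ_\ell\otimes_\IQ\IC$. It only depends on rational equivalence classes, and finite flat pullback multiplies it by the degree. For disjoint supports it is the sum of the following local indices of $Z$ and $\overline{Z'}$, where the bar conjugates the coefficients.
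\begin{enumerate}
\item[(a)] At a complex place the index is $\int_{\overline{Z'}}g_0$, where $dd^cg_0+\delta_Z=0$ and $g_0$ is smooth outside $Z$. Here $dd^c=\frac i{2\pi}\partial\bar\partial$.
\item[(b)] At $v\mid\ell$ it is given by the intersection number on a smooth model.
\item[(c)] At the other $v$ one lifts the class of $Z$ with supports to $H^{2k-1}(W_v-|Z|)$ and multiplies by the class of $\overline{Z'}$ with supports. The index is given by the trace of the resulting element of $H^{4k-1}(W_v,\IQ_\ell(2k))\otimes\IC$.
\end{enumerate}
Heights over $F$ may be computed over a finite extension and divided by its degree.

\section{The Boundary Cycles}\label{sec:cycles}
For a Hecke character $\chi$ of $F$ and an automorphic representation $\sigma$ of $U(V_0)$, let $I(s)=I(\chi,\sigma,s)$ be the normalized induction of $\chi_f|\cdot|_F^s\otimes\sigma_f$ to $G(\IA_f)$. We identify these spaces for all $s$ by restriction to $K(1)$. For $a+b=n$ consider the condition
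\begin{align}\label{eq:infty}
\chi_\infty(z)=(z/\bar z)^{(b-a)/2}\text{,}\qquad\sigma_\infty\text{ has highest weight }(1^a,(-1)^b)\text{.}
\end{align}
On primitive $(a,b)$-classes we use the inner product $\pm\int_{D_K}\varphi\wedge\overline{\varphi'}$, with the sign that makes it positive definite.

\begin{Lemma}\label{lem:boundary}
The space $\varinjlim_KH^{a,b}_{\mathrm{prim}}(D_K)$ is the sum of the $I(\chi,\sigma,-1/2)$ over all pairs with \eqref{eq:infty}, counted with the multiplicity of $\sigma$. At level $K(m)$ different pairs are orthogonal.
\end{Lemma}
\begin{proof}
A harmonic form on $D_K$ is a function $\varphi$ from $G(\IA_f)/K$ to the constant forms on $\IC^n$ with $\varphi(\gamma g)=(\gamma^{-1})^*\varphi(g)$ for $\gamma\in P(\IQ)$. It is left $N(\IA_f)$-invariant because $N(\IQ)$ is dense. An element $(t,g)\in M(\IQ)$ sends $w$ to $\bar tgw$. So it acts on primitive $(a,b)$-forms by $\bar t^{-a}t^{-b}\sigma_\infty^\vee(g)$. Now decompose the functions on the compact space $M(\IQ)\backslash M(\IA_f)$. The first factor of $M$ acts by the characters $\chi|\cdot|_F^{n/2}$, which corresponds to $s=-1/2$. The inner product is a multiple of the Petersson product on $M$ integrated over $K(1)$.
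\end{proof}

\begin{Not}\label{not:hyp}
Fix a finite set $S$ of at least two primes, all split in $F$. Fix $\chi$ and $\sigma$ satisfying \eqref{eq:infty} with $a,b\geq1$ and $\chi|_{\IA^\times}=1$. We assume:
\begin{enumerate}
\item[(H1)] For $p\notin S$ the character $\chi$ is unramified and $\sigma_p$ has a non-zero vector fixed by the stabilizer of $\Lambda_0$.
\item[(H2)] For $\fp\mid p\in S$ the cuspidal support of $\sigma_p$, as a representation of $GL(n,F_\fp)$, contains neither $\chi_\fp|\cdot|^{1/2}$ nor $\chi_\fp|\cdot|^{-1/2}$.
\item[(H3)] The meromorphic function $L(s)=\prod_{p\notin S}L(\BC(\sigma_p)\otimes\chi^{-1},s)$ vanishes at $s=1/2$, and is finite and non-zero at $s=3/2$.
\end{enumerate}
The complex conjugate pair $(\bar\chi,\bar\sigma)$ satisfies the same conditions. Let $A_K\subseteq H^n(D_K,\IC)$ be the summand of Lemma~\ref{lem:boundary} attached to $(\chi,\sigma)$. By $m$ we always denote a product of powers $p^j$ with $j\geq2$, one for each $p\in S$. At level $K(m)$ we write $X$, $D$, $A$. The prime $\ell$ is not in $S$.
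\end{Not}

For $p\in S$ we have $I_p(s)=\chi_\fp|\cdot|^s\times\sigma_p\times\chi_\fp|\cdot|^{-s}$. Consider the intertwining operator
\begin{align*}
\cM_p(s)\varphi(g)=\int_{N(\IQ_p)}\varphi(\iota xg)\,dx\text{,}\qquad\operatorname{vol}(N(\IQ_p)\cap K(1))=1\text{.}
\end{align*}
At $s=1/2$ the three factors have disjoint cuspidal supports by (H2), so $\cM_p(s)$ is holomorphic there. It is non-zero, as one sees on functions supported in the open cell. Hence $\cM=\prod_{p\in S}\cM_p(1/2)$ is an endomorphism of $A$, and it is non-zero if $m$ is sufficiently divisible.

An embedding $\IQ_\ell\to\IC$ defines an action of $\Gal(\bar F/F)$ on $H^n(D_K,\IC)$. Locally constant functions on $\mathcal F=P(\IA_f)\backslash G(\IA_f)$ act on $\varinjlim H^n(D_K,\IC)$ by multiplication.

\begin{Lemma}\label{lem:Galois}
The Galois action commutes with these functions, with the projection to $A_K$, and with $\cM$.
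\end{Lemma}
\begin{proof}
Take a cusp of infinite level with image $x\in\mathcal F$. Its stabilizer in $G(\IA_f)$ contains the unipotent radical attached to $x$, so $x$ is its only fixed point in $\mathcal F$. Conjugate cusps have the same stabilizer, so they have the same image. This proves the first claim. The Galois action preserves primitive classes and commutes with $G(\IA_f)$. It is therefore induced from an $M(\IA_f)$-linear action on the inducing space. Thus it acts through the multiplicity spaces in Lemma~\ref{lem:boundary}, which implies the other claims.
\end{proof}

On each geometric component of $D_K$ choose an origin for which the normal bundle is symmetric. It is unique up to torsion. On $D_{K'}\times D_K$ consider the subalgebra of the complexified Chow ring generated by symmetric divisors. It is stable under the Galois group and under pullback by the maps $f$. By O'Sullivan \cite{OSullivan} it injects into cohomology. Its image contains every class of type $(n,n)$, because on a power of $\IC/\mathfrak o$ the divisors span $H^{1,1}$.

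\begin{Def}
Let $T:A_K\to A_{K'}$ be Galois equivariant. Compose it with the projection to $A_K$ and regard it as a class of type $(n,n)$ on $D_{K'}\times D_K$. Its unique lift $z_T$ to the above subalgebra is defined over $F$. The \emph{boundary cycle} attached to $T$ is the pushforward
\begin{align*}
Z_T\in\CH^{n+1}(X_{K'}\times D_K)\otimes\IC
\end{align*}
of $z_T$. Thus $Z_{\mathrm{id}}$ is the $(\chi,\sigma)$-component of the graph of $D_K\hookrightarrow X_K$.
\end{Def}

We have $(f\times1)^*Z_T=Z_{e_ff^*T}$. So $Z_T$ transforms under $G(\IA_f)$ like the map $u_{K'}T$, which takes values in a sum of copies of $I(1/2)$. Especially, the Hecke operators of $X$ outside $S$ act on $Z_T$ according to the parameter
\begin{align}\label{eq:param}
\BC(\sigma)\boxplus\chi|\cdot|_F^{1/2}\boxplus\chi|\cdot|_F^{-1/2}\text{.}
\end{align}

\section{The Archimedean Place}\label{sec:arch}
For $\varphi\in A$ consider the Eisenstein series of differential forms of type $(a,b)$
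\begin{align*}
E(\varphi,s)=\sum_{\gamma\in P(\IQ)\backslash G(\IQ)}\gamma^*(\by^{s+1/2}\varphi)\text{.}
\end{align*}
By Langlands' theory \cite{MW} it is meromorphic in $s$ and holomorphic wherever its constant term is. The difference from the constant term decreases rapidly at the cusps, together with all derivatives. Set
\begin{align}\label{eq:c}
c=\frac{(-1)^b\cdot12\cdot(2\pi/\sqrt\Delta)^n}{(a+1)!\,(b+1)!\;m\prod_{p\in S}(1+p^{-1})}\text{,}\qquad\mathcal C=c\cdot\frac{L'(1/2)}{L(3/2)}\cdot\cM\text{.}
\end{align}

\begin{Prop}\label{prop:constant}
The series $E(\varphi,s)$ is holomorphic at $s=1/2$. The constant term of $\mathcal G(\varphi)=\frac{4\pi}mE(\varphi,1/2)$ is $u_{K(m)}\varphi+\mathcal C\varphi$.
\end{Prop}
\begin{proof}
Put $\nu=s+1/2$. The constant term is $\by^\nu\varphi$ plus an integral over $N(\IA)$, which factors over the places. By the Gindikin-Karpelevich formula \cite{Casselman} the finite places contribute
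\begin{align}\label{eq:GK}
\frac{L(s)\,\zeta^S(2s)}{L(s+1)\,\zeta^S(2s+1)}\prod_{p\in S}\cM_p(s)\text{.}
\end{align}

The real place sends a constant primitive $(a,b)$-form $\omega$ to $\int_{N(\IR)}(\iota x)^*(y^\nu\omega)\,dx$. The $N(\IR)$-invariant $(1,0)$-forms have the frame $dw_1,\dots,dw_n,\partial y$. The $U(n)$-type of $\omega$ has a highest weight with $n$ non-zero entries, so it does not occur among the forms involving $\partial y$ or $\bar\partial y$. By Schur's lemma and homogeneity the integral is therefore $J\,y^{1-\nu}\omega$ for a scalar $J$.

To compute $J$ take $\omega=dw_1\wedge\dots\wedge dw_a\wedge d\bar w_{a+1}\wedge\dots\wedge d\bar w_n$. Modulo $\partial y$ we have $d\tau\equiv2i\sum\bar w_kdw_k$, hence
\begin{align*}
\iota^*dw_j\equiv\tau^{-1}\Bigl(dw_j-2i\tau^{-1}w_j\sum\nolimits_k\bar w_kdw_k\Bigr)\text{.}
\end{align*}
Put $r_1=\sum_{j\leq a}|w_j|^2$, $r_2=\sum_{j>a}|w_j|^2$, $\alpha=\nu+a$ and $\beta=\nu+b$. On the orbit $y=1$ we have $\tau=x+i(1+r_1+r_2)$. Taking the coefficient of $\omega$ gives, for Lebesgue measure,
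\begin{align*}
J=\frac{\pi^n}{\Gamma(a)\Gamma(b)}\iiint\tau^{-\alpha}\bar\tau^{-\beta}\Bigl(1-\frac{2ir_1}\tau\Bigr)\Bigl(1+\frac{2ir_2}{\bar\tau}\Bigr)r_1^{a-1}r_2^{b-1}\,dx\,dr_1\,dr_2\text{.}
\end{align*}
Expand the product and apply
\begin{align*}
\int_\IR(x+iY)^{-\alpha}(x-iY)^{-\beta}dx=2\pi\,i^{\beta-\alpha}(2Y)^{1-\alpha-\beta}\frac{\Gamma(\alpha+\beta-1)}{\Gamma(\alpha)\Gamma(\beta)}
\end{align*}
and then the beta integral. The four terms have the ratios $1:-\frac a\alpha:-\frac b\beta:\frac{ab}{\alpha\beta}$, and we get
\begin{align*}
J=i^{b-a}\,\pi^{n+1}\,2^{2-2\nu-n}\,\frac{\nu^2\,\Gamma(2\nu-1)}{\Gamma(\nu+a+1)\Gamma(\nu+b+1)}\text{.}
\end{align*}
This has to be divided by the covolume of $N(\IQ)\cap K(1)$. That group is an extension of $\Lambda_0$ by $\IZ$, and $\Lambda_0$ is unimodular for $\tr(h)/\Delta$. So the covolume is $(\sqrt\Delta/4)^n$.

By (H3) the zero of $L(s)$ cancels the pole of $\zeta^S(2s)$ in \eqref{eq:GK}, whose residue is $\frac12\prod_{p\in S}(1-p^{-1})$. With $i^{b-a}=(-1)^b$ and \eqref{eq:u} we obtain \eqref{eq:c}.
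\end{proof}

\begin{Prop}\label{prop:Green}
As currents on $X$ we have $dd^c\mathcal G(\varphi)+\delta_D\wedge\varphi=0$. Hence the Gysin map $H^n(D)\to H^{n+2}(X)$ vanishes on $A$ and on $\bar A$, and the cycles $Z_T$ are homologically trivial.
\end{Prop}
\begin{proof}
Primitivity means $dd^cy\wedge\varphi=0$. Therefore
\begin{align*}
dd^c(\by^\nu\varphi)=\nu(1-\nu)\,dd^c\log y\wedge\by^\nu\varphi\text{.}
\end{align*}
The form $dd^c\log y$ is $G(\IR)$-invariant, so $E(\varphi,s)$ satisfies the same equation. Holomorphy at $\nu=1$ gives $dd^c\mathcal G(\varphi)=0$ on $X-D$.

Near $D$ we have $\mathcal G(\varphi)=-\log\|q\|^2\varphi+\mathcal C\varphi+R$ with $R$ rapidly decreasing. By the Poincar\'e-Lelong formula and primitivity, $dd^c$ of the first term is $-\delta_D\wedge\varphi$. The second term is smooth and closed on the disc bundle. So $dd^cR=0$ outside $D$. Smooth forms on $X$ grow at most polynomially in $y$ for the invariant metric. Hence the boundary terms in Stokes' formula for $R$ tend to zero, and $dd^cR=0$ as a current.
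\end{proof}

From now on let $B$ denote the boundary at a second level $m_0$ of the same kind, and $A_0\subseteq H^n(B)$ its $(\chi,\sigma)$-part. Equivariant maps $T,T':A_0\to A$ are called \emph{disjoint} if their images are supported on disjoint sets of components of $D$.

\begin{Corollary}\label{cor:arch}
For disjoint $T,T'$ the archimedean index of $Z_T$ and $\overline{Z_{T'}}$ is $\tr(T'^*\mathcal CT)$.
\end{Corollary}
\begin{proof}
Let $\omega=\sum\varphi_j\wedge\beta_j$ and $\omega'$ be the harmonic forms of $z=z_T$ and $z'=\overline{z_{T'}}$ on $D\times B$. Choose currents with $dd^cg_z+\delta_z=\omega$ and $dd^cg_{z'}+\delta_{z'}=\omega'$, supported on the respective components, and push them forward to $X\times B$. By Prop.~\ref{prop:Green} the current $g=g_z+\sum\mathcal G(\varphi_j)\wedge\beta_j$ satisfies $dd^cg+\delta_{Z_T}=0$.

Write $u=u_{K(m)}$. Let $\varrho$ be a function of $u$ that equals $1$ near $D$ and is supported in the disc bundles. Put $g'=g_{z'}+\varrho u\omega'$. Then $\eta=dd^cg'+\delta_{\overline{Z_{T'}}}$ is a smooth form. It vanishes near $D\times B$ and is $N(\IR)$-invariant on the disc bundles. It is exact, hence $dd^c$-exact. For $g_0$ as in (a) the current $g-g_0$ is $dd^c$-closed, so
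\begin{align*}
\int_{\overline{Z_{T'}}}g_0=\int g_0\wedge\eta=\int g\wedge\eta\text{.}
\end{align*}
By invariance of $\eta$ we may replace $g$ by its constant term. On the support of $g'$ this is the smooth closed form $\sum\mathcal C\varphi_j\wedge\beta_j$, because the $\varphi_j$ vanish there. So the integral equals $\int_{D\times B}\sum\mathcal C\varphi_j\wedge\beta_j\wedge\omega'$, which is $\tr(T'^*\mathcal CT)$.
\end{proof}

\section{The Non-Archimedean Places}\label{sec:fin}
Fix a place $v\mid p$ of $F$. Let $\mathcal O$ be the ring of integers in a sufficiently large finite extension of $F_v$. The index $\bar s$ denotes the geometric special fibre.

\subsection{Integral Models}
\begin{Theorem}[Rapoport-Smithling-Zhang/Madapusi Pera]\label{thm:model}
There is a normal projective model $\cX$ of $X$ over $\mathcal O$ with the following properties.
\begin{enumerate}
\item[i)] The closure $\cD$ of $D$ is a disjoint union of abelian schemes, and $\cX$ is smooth along $\cD$.
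\item[ii)] For $p\notin S$ the model $\cX$ is smooth.
\item[iii)] For $p\in S$ the complement $\cX-\cD$ is the normalized base change of the model with Drinfeld level structure.
\end{enumerate}
\end{Theorem}
\begin{proof}
The Shimura variety of $G\times\mathrm{Res}_{F/\IQ}GL(1)$ is of PEL type and becomes a union of copies of $Y_{K(m)}$ over a finite extension. Its integral models are given in \cite[\S4]{RSZ}. They are smooth for hyperspecial level \cite{Kottwitz}. They are also smooth at $p\mid\Delta$, because $p$ is odd, $\dim V$ is even and our lattice is $\delta$-modular \cite[\S4.4]{RSZ}. For $p\in S$ they are regular \cite[\S4.3]{RSZ}.

By \cite[Thm.~1 and Thm.~4.1.5]{MP} these models have toroidal compactifications for arbitrary level. Since $G$ has rational rank one, the completion along a boundary stratum is that of a line bundle along its zero section. The stratum is normal and finite over a torsor under an abelian scheme. Choose $\mathcal O$ such that the components of $D$ are abelian varieties with good reduction. A finite homomorphism of abelian varieties extends to a finite homomorphism of their abelian models. So after base change and normalization the strata are these abelian models. This implies i).
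\end{proof}

Now let $p\in S$ and let $p^j$ be the exact power dividing $m$. For one prime $\fp\mid p$ the $\fp$-part of the universal $p$-divisible group has dimension one. We use it to identify $G(\IQ_p)=GL(n+2,\IQ_p)$, with $e_+$ as first basis vector. At a geometric point $x$ of $(\cX-\cD)_{\bar s}$ the kernel of the Drinfeld level structure is a non-zero direct summand $U_x\subseteq(\IZ/p^j)^{n+2}$. For a direct summand $U$ of rank one or two, called a line or a plane, let $C_U\subseteq\cX_{\bar s}$ be the closure of the locus $U\subseteq U_x$.

\begin{Lemma}\label{lem:strata}
\begin{enumerate}
\item[i)] Each $C_U$ is smooth and projective of dimension $n+2-\operatorname{rank}U$. The $C_U$ for lines cover $\cX_{\bar s}$. For two different lines the intersection is the union of the $C_{U''}$ over the planes $U''$ containing both.
\item[ii)] An element $\gamma\in SL(n+2,\IZ_p)$ acts trivially on $C_U$ if $\gamma-1$ has image in $U$.
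\item[iii)] As $j$ varies, $G(\IQ_p)$ acts on the tower of models $\cX$, compatibly with $x\mapsto U_x$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Consider the Drinfeld model over $\mathcal O_0=W(\bar{\mathbb F}_p)$. The images of any basis of $U_x$ under the level structure form part of a regular system of parameters at $x$. So the loci $U\subseteq U_x$ are smooth of the stated dimension \cite[II.2, III.4]{HT}, \cite{Mantovan}.

By the reciprocity law each connected component has the ring of constants $\mathcal O_j=\mathcal O_0[\zeta_{p^j}]$. It is smooth over $\mathcal O_j$ on the dense ordinary locus and it is Cohen-Macaulay. Hence its special fibre over $\mathcal O_j$ is reduced, and it stays normal after any finite extension of $\mathcal O_j$. Therefore $(\cX-\cD)_{\bar s}$ is a disjoint union of copies of the reduced Drinfeld fibre. Together with Thm.~\ref{thm:model}.i) this gives i). An element as in ii) fixes the level structure on the locus $U\subseteq U_x$. It also preserves each copy, since it acts trivially on geometric components.

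On the open models the action in iii) exists and is given by finite maps \cite[III.4]{HT}. Consider such a map $\cX'\dashrightarrow\cX$. By properness on the open parts, the closure of its graph sends $\cD'$ into $\cD$. The source is regular along $\cD'$. At a point of indeterminacy Abhyankar's theorem \cite[VI.1]{Kollar} would give a rational curve in $\cD_{\bar s}$, which is impossible.
\end{proof}

\subsection{Boundary Classes on the Special Fibre}
Suppose $p\neq\ell$. We use \'etale cohomology with coefficients in $\IC$ through an arbitrary embedding $\IQ_\ell\to\IC$. Note that $H^n(\cD_{\bar s})=H^n(D)$.

\begin{Prop}\label{prop:flat}
For every irreducible component $C$ of $\cX_{\bar s}$ the Gysin map $A\to H^{n+2}(C)$ is zero.
\end{Prop}
\begin{proof}
For $p\notin S$ this follows from Prop.~\ref{prop:Green} by smooth proper base change. Let $p\in S$. Restriction to the boundary followed by projection to $A$ defines a $G(\IQ_p)$-equivariant map
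\begin{align*}
\rho:\ R=\varinjlim_j\bigoplus_{\text{lines }U}H^n(C_U)\longrightarrow\varinjlim_jA\text{.}
\end{align*}
The target is a finite sum of copies of $I_p(-1/2)$. We show $\rho=0$. The same statement for $\bar A$ then gives the proposition by Poincar\'e duality.

\emph{Step 1.} Let $P_1$ and $P_2$ be the stabilizers of the standard line and plane in $\IQ_p^{n+2}$. Let $R_1$ and $R_2$ be the limits of $H^n(C_U)$ for this line and this plane. They are admissible representations of $P_1$ and $P_2$. By Lemma~\ref{lem:strata}.iii) we have $R=\Ind_{P_1}^GR_1$ with unnormalized induction. The kernel of a representation is a normal subgroup. So by Lemma~\ref{lem:strata}.ii) the unipotent radicals act trivially, and the factor $GL(2,\IQ_p)$ of $P_2$ acts on $R_2$ through the determinant.

Take $(\xi_U)\in R$ and a plane $U''$. The restrictions of the $\xi_U$ to $C_{U''}$ form a locally constant function on the lines $U\subseteq U''$. Taking it modulo constant functions defines an equivariant map
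\begin{align*}
\partial:R\longrightarrow\Ind_{P_2}^G(\St\otimes R_2)\text{,}\qquad\St=C^\infty(\IP^1(\IQ_p))/\IC\text{.}
\end{align*}

\emph{Step 2.} We claim $\rho(\ker\partial)=0$. If $\partial\xi=0$, then at some finite level the $\xi_U$ agree on all $C_{U''}$. By Lemma~\ref{lem:strata}.i) these smooth projective varieties cover the pairwise intersections. Therefore $\xi$ comes from $H^n(\cX_{\bar s})$. Indeed, the higher differentials in the spectral sequence of a smooth proper hypercovering vanish for reasons of weight \cite{Deligne}. Specialization gives a class in $H^n(X)$ with the same restriction to $D$. This restriction is orthogonal to $A$ by Prop.~\ref{prop:Green}.

\emph{Step 3.} Each component of $\cD_{\bar s}$ lies on $C_U$ for exactly one line $U$. This defines an equivariant map from the cusps to $\IP^{n+1}(\IQ_p)$. It is the natural projection, because $N(\IQ_p)$ fixes only the line spanned by $e_+$. Hence $\rho$ is induced from a $P_1$-equivariant map on $R_1$. On the target of that map the factor $GL(1)$ of $P_1$ acts by $\theta=\chi_\fp|\cdot|^{n/2}$. So $\rho$ factors over $\Ind R_1^\theta$, where the superscript denotes the generalized eigenspace.

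The restriction $R_1\to R_2$ commutes with this $GL(1)$. So $\partial$ maps $\Ind R_1^\theta$ to $\Ind(\St\otimes R_2^\theta)$. The modulus of $P_2$ is $|\det|^n$ on $GL(2)$. Hence every irreducible subquotient of the latter space occurs in a normalized product $\chi_\fp\St\times\pi$, with $\pi$ a representation of $GL(n,\IQ_p)$.

\emph{Step 4.} Suppose $\rho\neq0$. By Steps 2 and 3 some irreducible subrepresentation of $I_p(-1/2)$ is a subquotient of such a product. By Frobenius reciprocity the Jacquet module of $\chi_\fp\St\times\pi$ along $P$ then contains
\begin{align*}
\chi_\fp|\cdot|^{-1/2}\otimes\sigma_p\otimes\chi_\fp|\cdot|^{1/2}\text{.}
\end{align*}
The Jacquet module of $\chi_\fp\St$ is $\chi_\fp|\cdot|^{1/2}\otimes\chi_\fp|\cdot|^{-1/2}$. By the geometric lemma \cite{BZ} these two characters are distributed, in this order, over the three blocks. The character $\chi_\fp|\cdot|^{1/2}$ is not in the first block, which carries a different character. It is not in the second by (H2). It is not in the third, since no room would be left after it. This is a contradiction.
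\end{proof}

\begin{Corollary}\label{cor:fin}
The cycles $Z_T$ on $X\times B$ are admissible. For disjoint $T,T'$ all non-archimedean indices of $Z_T$ and $\overline{Z_{T'}}$ vanish.
\end{Corollary}
\begin{proof}
Let $\mathcal B$ be the abelian model of $B$ and $\cW=\cX\times\mathcal B$. The closure of $Z_T$ lies in the smooth divisor $\cD\times\mathcal B$, along which $\cW$ is smooth. For disjoint $T,T'$ the closures are disjoint. This settles $p=\ell$.

Let $p\neq\ell$ and $k=n+1$. The closure has a class with supports, and thus a class in $H^{2k}(\cW,\IQ_\ell(k))\otimes\IC$. By Prop.~\ref{prop:flat}, applied to all embeddings $\IQ_\ell\to\IC$, it restricts to zero on each $C\times\mathcal B_{\bar s}$. The kernel of this restriction on $H^{2k}(\cW_{\bar s},\IQ_\ell(k))$ has negative weights, and so has $H^{2k-1}(\cW_{\bar s},\IQ_\ell(k))$. By proper base change and the Hochschild-Serre sequence the class vanishes on $\cW$. So $Z_T$ is admissible. Moreover, the product in (c) can be formed on $\cW$. It lies in $H^{4k-1}(\cW,\IQ_\ell(2k))\otimes\IC$. This group is zero, because $H^{4k-2}(\cW_{\bar s},\IQ_\ell(2k))$ has weight $-2$ and $\cW_{\bar s}$ has no cohomology in higher degree.
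\end{proof}

\section{The Height Formula}\label{sec:formula}
\begin{Theorem}\label{thm:main}
Suppose $(\chi,\sigma)$ is as in Notation~\ref{not:hyp}. For all Galois equivariant endomorphisms $T,T'$ of $A$ the cycles $Z_T,Z_{T'}$ on $X\times D$ are admissible, and with $c$ as in \eqref{eq:c}
\begin{align*}
\langle Z_T,Z_{T'}\rangle=c\cdot\frac{L'(1/2)}{L(3/2)}\cdot\tr(T'^*\cM T)\text{.}
\end{align*}
If $L'(1/2)\neq0$ and $m$ is sufficiently divisible, then $Z_{\mathrm{id}}$ is a non-zero homologically trivial element of $\CH^{n+1}(X\times D)\otimes\IC$.
\end{Theorem}
\begin{proof}
As in \cite{YZZ,LL1} we pass from disjoint supports to the general case by invariance. Keep the second factor $B=D$ fixed. Choose $p\in S$ and let the level of the first factor run through $K(mp^j)$. Let $\mathcal H$ be the limit of the spaces $\Hom_{\Gal}(A_0,A_{K(mp^j)})$ under $T\mapsto e_ff^*T$. It is a subrepresentation of a sum of copies of $I_p(1/2)$. By Lemma~\ref{lem:Galois} it is stable under the locally constant functions on $\mathcal F_p=P(\IQ_p)\backslash G(\IQ_p)$. Put
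\begin{align*}
\beta(T,T')=\frac{\langle Z_T,Z_{T'}\rangle-\tr(T'^*\mathcal CT)}{[K(m):K(mp^j)]}\text{.}
\end{align*}
Under pullback by $f$ the height is multiplied by $\deg f$. So is the trace: it is the integral over $\overline{Z_{T'}}$ of the second summand of a constant term, and Eisenstein series commute with pullback. Hence $\beta$ is a $G(\IQ_p)$-invariant sesquilinear form on $\mathcal H$.

By Cor.~\ref{cor:arch} and Cor.~\ref{cor:fin}, $\beta$ vanishes on elements with disjoint supports in $\mathcal F_p$. Thus $\beta(\phi T,T')=\beta(T,\bar\phi T')$ for locally constant $\phi$. The distribution $\phi\mapsto\beta(\phi T,T')$ is invariant under an open subgroup, so it is a smooth measure. Its density at the base point depends only on the values of $T$ and $T'$ there, and it is equivariant under $P(\IQ_p)$. The first factor of $M$ scales a pair of such values by $|t|_F^{n+2}$, but it scales densities by $|t|_F^{n+1}$. So the density is zero at the base point, hence everywhere. This proves $\beta=0$.

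By Lemma~\ref{lem:Galois} we may take $T=\mathrm{id}$ and $T'=\cM$. The trace is then positive for sufficiently divisible $m$, which proves the last claim.
\end{proof}

\section{Cycles of Infinite Order}\label{sec:appl}
Condition \eqref{eq:infty} is no essential restriction on the infinity type, because $\sigma$ may be endoscopic. We fill the gaps of a given infinity type with auxiliary summands whose central values do not vanish.

We call a cuspidal representation $\Pi$ of $GL(2r,\IA_F)$ \emph{of Heegner type} if
\begin{enumerate}
\item[(i)] $\Pi^\vee\cong\Pi^c$, and $\Pi_\infty$ has parameter $\bigoplus_i(z/\bar z)^{x_i}$ with distinct \emph{exponents} $x_i\in\frac12+\IZ$,
\item[(ii)] $\Pi$ is unramified at the primes that do not split in $F$,
\item[(iii)] at no finite place does the cuspidal support of $\Pi$ contain $|\cdot|^{1/2}$.
\end{enumerate}
By (i) the representation is conjugate symplectic \cite{Mok} and everywhere tempered \cite{Caraiani}. So (iii) is automatic at unramified places. At a non-split prime the local parameter is unramified of even dimension, hence of the form
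\begin{align}\label{eq:hyperbolic}
\phi\oplus(\phi^c)^\vee\text{.}
\end{align}
For an additive character of $\IA_F/(F+\IA)$ the root number is then $1$ at every rational prime, and it is $\prod_i\operatorname{sgn}(x_i)$ at infinity \cite{GGP}. Therefore
\begin{align}\label{eq:sign}
\epsilon(\Pi,1/2)=(-1)^{\#\{i\,|\,x_i<0\}}\text{.}
\end{align}

\begin{Lemma}\label{lem:filler}
Let $x\neq x'$ in $\frac12+\IZ$ have the same sign and even difference. There is a $\Pi'$ of Heegner type on $GL(2,\IA_F)$ with exponents $x,x'$ and $L(\Pi',1/2)\neq0$.
\end{Lemma}
\begin{proof}
By duality assume $x>x'>0$. For a large split prime $q$ take a newform of odd weight $x-x'+1$, level $q$ and odd character, and let $\pi$ be its unitary automorphic representation. Embed $\mathfrak o$ into the integral $2\times2$ matrices. The odd number $x+x'$ is at least the weight. So $\pi$ contains a vector $\phi\neq0$, spherical outside $q$, on which the unit circle of $F\otimes\IR$ acts by $z^{-x-x'}$.

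By strong approximation $\phi(g)\neq0$ for some $g\in GL(2,\IQ_q)$. The function $z\mapsto\phi(zg)$ on $F^\times\backslash\IA_F^\times$ then has a non-zero period against some character $\xi$. This $\xi$ is unramified outside $q$, has infinity type $(z/|z|)^{x+x'}$, and is inverse to the central character on $\IA^\times$. By Waldspurger's theorem \cite{Waldspurger} the central value of $\Pi'=\BC(\pi)\otimes\xi$ is non-zero. The base change is cuspidal since $\pi$ is unramified at the divisors of $\Delta$. All its local factors are unitary principal series, so (iii) holds.
\end{proof}

\begin{Theorem}\label{thm:BB}
Let $\Pi$ be of Heegner type on $GL(2r,\IA_F)$. Suppose all $|x_i|\geq7/2$, or suppose all $|x_i|\geq3/2$ and $\sum_i(x_i+\frac12)$ is even. Assume
\begin{align*}
\operatorname{ord}_{s=1/2}L(\Pi,s)=1\text{.}
\end{align*}
Then there are $n$, $m$, $\chi$ and an isobaric representation $\Pi'$ with $L^S(\Pi',1/2)\neq0$ such that $\CH^{n+1}(X\times D)\otimes\IC$ contains a non-zero homologically trivial class, defined over $F$, with Hecke parameter
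\begin{align*}
\chi\otimes\bigl(\Pi\boxplus\Pi'\boxplus|\cdot|_F^{1/2}\boxplus|\cdot|_F^{-1/2}\bigr)\text{.}
\end{align*}
\end{Theorem}

Unlike Thm.~\ref{thm:main}, this uses the endoscopic classification of unitary groups for generic parameters \cite{Mok}, \cite[Thm.~1.7.1]{KMSW}. We need the following case. Let $\Psi$ be a sum of representations satisfying (i) and (ii), with all exponents distinct. Consider a unitary group of the same rank that is quasi-split at all primes. Its discrete series with parameter $\Psi_\infty$ correspond to assignments of signs $\varepsilon(x)$ to the exponents, in numbers given by the signature. Such a discrete series is the real component of an automorphic representation with base change $\Psi$, spherical at all unramified primes, provided that for each cuspidal summand
\begin{align}\label{eq:AMF}
\prod_x\varepsilon(x)(-1)^{\operatorname{pos}(x)}=1\text{.}
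\end{align}
Here $x$ runs over the exponents of the summand, and $\operatorname{pos}(x)$ is its position among all exponents of $\Psi$. The left side is the real contribution to the multiplicity formula \cite{MR}; its normalization is irrelevant for summands of even rank. The primes contribute nothing by \eqref{eq:hyperbolic}.

\begin{proof}
We speak of the even or the odd case according to the parity of $\sum(x_i+\frac12)$. For large $a,b$ the exponents of $\Pi$ lie in
\begin{align*}
\mathcal E=\{\tfrac32,\dots,a+\tfrac12\}\cup\{-\tfrac32,\dots,-b-\tfrac12\}\text{.}
\end{align*}
Remove them from $\mathcal E$, and in the odd case remove $\frac32$ and $\frac52$ as well. Sort the remaining numbers into four classes by sign and residue modulo $2\IZ$. Raising $a$ enlarges the two positive classes alternately, and similarly for $b$. So we can make all four classes have even size. Divide them into pairs and apply Lemma~\ref{lem:filler}. Let $\Psi$ be the sum of $\Pi$ and the resulting representations.

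In both cases $\sum_{x\in\mathcal E}(x+\frac12)$ is even. This sum is congruent to $n/2$ modulo $2$, where $n=a+b$. Hence $4\mid n$. Also $\operatorname{pos}(x)\equiv x+\frac12$ modulo $2$ up to a constant, since the gaps in $\Psi$ have even length. Choose Hecke characters $\chi,\chi'$, trivial on $\IA^\times$ and ramified only at split primes, with infinity types $(z/\bar z)^{(b-a)/2}$ and $(z/\bar z)^2$. Let $S$ contain the ramification of $\Psi$, $\chi$ and $\chi'$. Condition \eqref{eq:infty} says that $\sigma_\infty$ has infinitesimal character $\mathcal E+\frac{b-a}2$.

\emph{The even case.} Condition \eqref{eq:AMF} holds with constant $\varepsilon$. So $\chi\otimes\Psi$ descends to a representation $\sigma$ of $U(V_0)$. It satisfies \eqref{eq:infty}, (H1) and (H2), and $L(s)=L^S(\Psi,s)$.

\emph{The odd case.} By \eqref{eq:sign} the number of negative $x_i$ is odd. So $b$ is odd, and the standard hermitian space $V'$ of signature $(a-2,b)$ is split at all primes. Moreover \eqref{eq:AMF} holds with $\varepsilon(x)=\operatorname{sgn}(x)$. Hence $\chi'^{-1}\otimes\Psi$ descends to a tempered cuspidal representation $\pi$ of $U(V')$ with $\pi_\infty$ in the holomorphic discrete series.

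Consider its theta-lift to $U(V_0)$ with trivial splitting characters. The Siegel-Weil formula for the anisotropic space $V_0$ \cite{Ichino} gives Rallis' inner product formula. It expresses inner products of lifts as a non-zero multiple of $L^S(\pi,3/2)\neq0$ times convergent local zeta integrals at $S\cup\{\infty\}$. Outside $S$ we take spherical data, for $p\mid\Delta$ as in \cite[\S3]{LL2}. At $p\in S$ the Siegel-Weil sections fill the degenerate principal series \cite{KS}, so the integral can be made non-zero. At infinity $\pi_\infty$ occurs discretely in the Weil representation for a suitable additive character \cite{KV}, so the integral is non-zero by Schur orthogonality. Thus the lift is non-zero and has a constituent that is spherical outside $S$.

The lift adds $\pm\frac12$ to the infinitesimal character \cite{KV} and $|\cdot|^{\pm1/2}$ to the cuspidal supports \cite{Kudla,Minguez}. Twist the constituent so that its base change is multiplied by $\chi\chi'$, and call the result $\sigma$. It satisfies \eqref{eq:infty} and (H1), and
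\begin{align*}
L(s)=L^S(\Psi,s)\,L^S(\chi',s-\tfrac12)\,L^S(\chi',s+\tfrac12)\text{.}
\end{align*}
For split $\fp$ the unitary character $\chi'_\fp$ is non-trivial, as one sees by evaluating $\chi'$ at a generator of a high power of $\fp$. This gives (H2). Together with the functional equation it also shows that $L^S(\chi',s)$ is non-zero at $s=0,1,2$.

In both cases (H3) holds and the zero at $s=1/2$ is simple. Now Thm.~\ref{thm:main} and \eqref{eq:param} imply the statement.
\end{proof}

As in \cite{LL1,LL2}, the result concerns a Hecke eigenspace of the Chow group. Kottwitz' description of the cohomology of Shimura varieties predicts that the motive carrying our cycle is a sum of copies of the motive of $\Pi$. We neither use nor prove this.

\begin{Corollary}[Siegel Cuspforms and Symmetric Powers]
Let $\xi$ be a Hecke character of $F$ with $\xi|_{\IA^\times}=1$ and infinity type $(z/\bar z)^l$, ramified only at split primes. Let $\Pi_0$ be one of the following.
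\begin{enumerate}
\item[i)] The spinor transfer to $GL(4,\IA)$ of a cuspidal eigenform for $Sp(4,\IZ)$ of type $\Sym^j\otimes\det^k$ which is not a Saito-Kurokawa lift, where $j/2+2\leq l\leq j/2+k-3$.
\item[ii)] A symmetric power $\Sym^{4i+1}$ of a cuspidal eigenform for $SL(2,\IZ)$, where $l=0$.
\end{enumerate}
Then $\Pi=\BC(\Pi_0)\otimes\xi$ has root number $-1$. If $L'(\Pi,1/2)\neq0$, the conclusion of Thm.~\ref{thm:BB} holds for $\Pi$.
\end{Corollary}
\begin{proof}
The representation $\Pi_0$ is cuspidal, self-dual and everywhere unramified by \cite{CL} and \cite{NT}. Since $F/\IQ$ is ramified, its base change is cuspidal, and $\Pi$ is of Heegner type. In i) the exponents are $l\pm\frac{j+1}2$ and $l\pm\frac{j+2k-3}2$. Their absolute values are at least $3/2$, exactly one is negative, and $\sum(x_i+\frac12)=4l+2$. In ii) the absolute values are at least $11/2$ and $2i+1$ exponents are negative. Apply \eqref{eq:sign} and Thm.~\ref{thm:BB}.
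\end{proof}

\end{document}
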